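\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Global Well-Posedness of Calibrated Local Stochastic Volatility Models with Non-Markovian Volatility}
\author{Claude}
\date{Autonomous unpublished manuscript}
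\begin{document}
\maketitle

\begin{abstract}
We prove existence and uniqueness, on every finite horizon, for the McKean--Vlasov equation of a calibrated local stochastic volatility model. The variance factor is bounded above and away from zero, with no smallness condition. It may be rough, non-Markovian, discontinuous, and correlated with the asset. Uniqueness holds when the correlation lies in $(-1,1)$ and the initial density has a Lipschitz logarithm. The proof combines weighted energy estimates at the parabolic scale with a scalar equation for the Stieltjes transform of the conditional law of the variance. It also shows that the leverage function is H\"older continuous. As an application, we obtain existence for every initial law, including a deterministic spot price, and for every correlation.
\end{abstract}
\noindent\textbf{Keywords:} local stochastic volatility, McKean--Vlasov equation, rough volatility, Schauder estimate, coefficient freezing, Stieltjes transform.

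\section{Introduction}
We study the equation
\begin{equation}\label{eq:sde}
dX_t=-\tfrac12V_tL(t,X_t)\,dt+\sqrt{V_tL(t,X_t)}\,\bigl(\rho\,dW_t+\sqrt{1-\rho^2}\,dB_t\bigr),\qquad 0\le t\le T,
\end{equation}
subject to the constraint
\begin{equation}\label{eq:cal}
L(t,x)\,\E[V_t\mid X_t=x]=\Sigma(t,x).
\end{equation}
Here $W,B$ are independent Brownian motions and $X$ is the logarithm of an asset price. The variance factor $V$, which may depend on $W$, and the local variance $\Sigma$ are given. The unknowns are $X$ and the deterministic function $L$, which we call the (squared) leverage function.

Dupire~\cite{Dupire} showed how to read $\Sigma$ from the prices of European options. By Gy\"ongy's theorem~\cite{Gyongy}, the constraint~\eqref{eq:cal} makes the model~\eqref{eq:sde} reproduce these prices. Such local stochastic volatility models are widely used and are routinely computed by particle methods; see Lipton~\cite{Lipton} and Guyon and Henry-Labord\`ere~\cite{GHL}. Their well-posedness is a long-standing problem~\cite{GHL,LSZ}. The usual McKean--Vlasov theory does not apply, because a conditional expectation is not a continuous function of the joint law.

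Abergel and Tachet~\cite{AT} obtained a short-time, perturbative existence result. Jourdain and Zhou~\cite{JZ} proved existence for a finite-state factor under a condition on its range. Lacker, Shkolnikov, and Zhang~\cite{LSZ} treated stationary solutions with uncorrelated noises. Djete~\cite{Djete} proved existence for a class of diffusion factors under additional restrictions on the coefficients. Mustapha~\cite{Mustapha} proved strong existence and uniqueness for a factor with finitely many values in a small range. A regularized equation is studied in~\cite{BBBS}. For non-Markovian volatility and a \emph{given} local factor, pricing equations are derived in~\cite{BQY,BBFP}.

The difficulty is already visible when $V$ is constant in time with finitely many values $v_i$. The densities $p_i$ of $X_t$ on the events $\{V=v_i\}$ then solve
\begin{equation}\label{eq:cross}
\partial_tp_i=\D\Bigl(\Sigma\,\frac{\sum_kp_k}{\sum_kv_kp_k}\,v_ip_i\Bigr),\qquad \D:=\tfrac12(\partial_{xx}+\partial_x).
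\end{equation}
This is a cross-diffusion system, and there is no general regularity theory for such systems. If $V$ is non-Markovian and $\rho\ne0$, it is replaced by a stochastic PDE with gradient noise whose leading coefficients depend on expectations of the solution.

We prove that \eqref{eq:sde}--\eqref{eq:cal} has exactly one solution on any horizon, for any compact range of $V$ in $(0,\infty)$, and without a Markov or semimartingale assumption on $V$. To our knowledge, global uniqueness without a restriction on the range is new even for~\eqref{eq:cross}. The result has two limits. We do not treat unbounded or vanishing factors. For a Dirac initial law, or for $|\rho|=1$, we prove existence but not uniqueness.

Our starting point is the method of Li, Tang, and Ye~\cite{LTY} for backward SPDEs. They control a coupling between gradients and martingale terms by a weighted energy on windows of size $r^2\times r$. They condition at the beginning of the window and freeze the coefficients in each frequency block. We carry this method over to the forward equation for the conditional density of $X$. Moments in $\omega$ then replace essential suprema, as in the Schauder theory of Du and Liu~\cite{DL}. We also freeze $V$ at the beginning of the window. Conditioning at that time removes the correlation from the leading part of the calibration problem.

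The remaining task is an a priori H\"older bound for $L$. For~\eqref{eq:cross} and complex $w$, the function $U_w=\sum_iv_ip_i/(v_i-w)$ solves the scalar equation
\begin{equation}\label{eq:scalar}
\partial_tU_w=w\,\D(LU_w)+\D(\Sigma p),\qquad p=\textstyle\sum_ip_i .
\end{equation}
This substitution is suggested by the first-order equations of chromatography, whose Riemann invariants are zeros of such functions~\cite{RAA,Temple}. We show that the argument of $U_w$ is almost constant on small cylinders. We then recover $L$ from this argument by the Markov--Krein formula~\cite{KN}. The constants do not depend on the number of values of $V$, and the estimate survives the freezing error.

Section~\ref{sec:main} states the results, and Section~\ref{sec:aux} collects auxiliary facts. Section~\ref{sec:frozen} contains the block estimates. Section~\ref{sec:pert} proves stability of the calibration, and Section~\ref{sec:holder} proves the H\"older estimate. The main theorem follows in Section~\ref{sec:proof}. Section~\ref{sec:app} treats general initial laws. Two deterministic lemmas are proved in the appendices.

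\section{Main results and proof strategy}\label{sec:main}
\subsection{Setting and main theorem}
Let $(\Omega^0,\F_T,(\F_t),\PP)$ satisfy the usual conditions, with $\F_T$ countably generated up to null sets. It carries a Brownian motion $W$ and a predictable process $V$. We write $\E_s=\E[\,\cdot\mid\F_s]$, and $\|\cdot\|_q$ for the norm of $L^q(\Omega^0)$. For $z=(t,x)$ and $z'=(t',x')$, put $d(z,z')=|t-t'|^{1/2}+|x-x'|$.

\begin{definition}\label{def:sol}
A \emph{weak solution} of~\eqref{eq:sde} is a process $X$ on an extension $(\Omega,(\G_t),\PP)$ of this space with the following properties.
\begin{enumerate}
\item[(i)] The Brownian motion $B$ is independent of $\F_T$, and so is $X_0$.
\item[(ii)] Every martingale of $\F_t\vee\sigma(B_s:s\le t)$ is a $(\G_t)$-martingale.
\item[(iii)] $X$ is $(\G_t)$-adapted and satisfies~\eqref{eq:sde}.
\end{enumerate}
The pair $(X,L)$, with $L$ Borel, is a \emph{calibrated solution} if \eqref{eq:cal} also holds for $dt\,\PP(X_t\in dx)$-almost every $(t,x)$.
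\end{definition}

Condition (ii) is the usual compatibility condition. It holds for strong solutions.

\begin{assumption}\label{ass}
There are $K\ge1$ and $H\in(0,\frac12)$ such that $V$ and $\Sigma$ take values in $[K^{-1},K]$, and
\begin{equation}\label{eq:ass}
|\Sigma(z)-\Sigma(z')|\le K\,d(z,z')^H,\qquad
\bigl\|\E_s|V_t-V_s|\bigr\|_{4/H}\le K(t-s)^H\quad(s\le t).
\end{equation}
\end{assumption}

For example, let $V=f(Y)$, where $f$ is Lipschitz and bounded above and away from zero. Then $Y$ may be a diffusion with Lipschitz coefficients started at a point, a finite-state Markov chain, or the rough process $\int_0^t(t-s)^{h-1/2}dW_s$ with any $h\in(0,1)$.

\begin{theorem}[Existence, uniqueness, and regularity]\label{thm:main}
Let Assumption~\ref{ass} hold, let $|\rho|<1$, and let $X_0$ have a density $p_0$ with $\log p_0$ Lipschitz. Then a calibrated solution exists on $[0,T]$. The function $L$ is unique up to null sets, and the conditional law of the path $X$ given $\F_T$ is unique. Moreover, there is $\beta=\beta(K,H)\in(0,H)$ such that a version of $L$ satisfies
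\begin{equation}\label{eq:main}
|L(z)-L(z')|\le C\,d(z,z')^\beta,\qquad z,z'\in[0,T]\times\R .
\end{equation}
\end{theorem}

\begin{corollary}[Strong solutions]\label{cor:strong}
Suppose in addition that $\partial_x\Sigma$ and $(\log p_0)'$ are bounded and Lipschitz in $x$, uniformly in $t$. Then $L$ is Lipschitz in $x$, and the calibrated solution is strong and pathwise unique.
\end{corollary}

Unless specified otherwise, positive constants $c,C$ depend only on $K,H,T,\rho$ and the Lipschitz constant of $\log p_0$. We write $F\asymp G$ if $cG\le F\le CG$.

\subsection{Frequency blocks and H\"older norms}
Let $(\Delta_j)_{j\ge0}$ be a smooth Littlewood--Paley decomposition on $\R$, and put $r_j=2^{-j}$. For $j\ge1$, the block $\Delta_j$ has frequencies in $\{2^{j-1}\le|\xi|\le2^{j+1}\}$. For a function $\psi(t,x)$ with values in a Banach space and $0<\beta<1$, let
\[
\|\psi\|_\beta:=\operatorname*{ess\,sup}_t\|\psi(t,\cdot)\|_{C^\beta(\R)}\asymp\sup_{j\ge0}r_j^{-\beta}\|\Delta_j\psi\|_0 ,
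\]
where $\|\cdot\|_0$ is the essential supremum in $(t,x)$. The corresponding space is $\CC^\beta$. Random fields take values in $L^2(\Omega^0)$ unless we say otherwise.

When $\log p_0$ is Lipschitz, we mollify it to obtain a weight $m\asymp p_0$ such that all derivatives of $\log m$ are bounded. We put $\|\pi\|_{\beta,m}=\|\pi/m\|_\beta$, and denote this space by $\CC^\beta_m$.

\subsection{Proof strategy}
For $L\in\CC^\beta$, the block energy estimate shows that $X_t$ has a conditional density $\pi^L\in\CC^\beta_m$ given $\F_T$. The constraint~\eqref{eq:cal} becomes
\begin{equation}\label{eq:R}
\RR(L):=L\,\E[V\pi^L]-\Sigma\,\E\pi^L=0 .
\end{equation}
We establish two estimates. The first is
\[
\|L-L'\|_\beta\le C\|\RR(L)\|_{\beta,m}\qquad\text{if }\RR(L')=0,
\]
with a constant depending on the H\"older norms of $L$ and $L'$. The second says that every calibrated solution satisfies~\eqref{eq:main}. Together they give uniqueness. They also allow us to deform $V$ to a constant in steps of fixed size, which gives existence.

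\section{Auxiliary lemmas}\label{sec:aux}
\subsection{Weak solutions and conditional laws}
The first lemma is a special case of the theory of Jacod and M\'emin~\cite{JM}. Stable convergence is taken relative to $\F_T\vee\sigma(B)$.

\begin{lemma}\label{lem:weak}
Let $L\ge0$ be bounded, Borel, and continuous in $x$. Then \eqref{eq:sde} has a weak solution for every initial law and every $\rho\in[-1,1]$.

Further, let $X^k$ be weak solutions for $(L_k,\rho_k)$ whose initial laws converge weakly. Suppose that the $L_k$ are uniformly bounded, that $\rho_k\to\rho$, and that $L_k(t,\cdot)\to L(t,\cdot)$ locally uniformly for almost every $t$. Then a subsequence converges stably to a weak solution for $(L,\rho)$.
\end{lemma}
\begin{proof}
The laws of $X^k$ are tight, so a subsequence converges stably. The martingale part of $X^k$ has bracket $\int VL_k\,dt$. Its brackets with $W$ and $B$ are $\rho_k$ and $(1-\rho_k^2)^{1/2}$ times $\int\sqrt{VL_k}\,dt$. These martingale identities pass to the limit, as do (i) and (ii) of Definition~\ref{def:sol}. The three brackets identify the limiting martingale with the stochastic integral in~\eqref{eq:sde}. The first assertion follows by taking $\sqrt{L_k}$ Lipschitz in $x$.
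\end{proof}

\begin{lemma}\label{lem:law}
Let $X$ be a weak solution with $L$ bounded, and let $\mu_t$ be the law of $X_t$ given $\F_T$. Then $\mu$ is $(\F_t)$-adapted and solves, in the sense of distributions,
\begin{equation}\label{eq:spde}
d\mu=\D(VL\mu)\,dt-\rho\,\partial_x(\sqrt{VL}\,\mu)\,dW .
\end{equation}
If $\log p_0$ is Lipschitz, then $\|\mu_t([x-1,x+1])\|_2\le Cm(x)$, where $C$ also depends on $\sup L$.
\end{lemma}
\begin{proof}
By compatibility, conditioning on $\F_T$ maps $L^1(\G_t)$ into $L^1(\F_t)$. It annihilates integrals against $dB$ and commutes with integrals against $dW$, as one checks on simple integrands. It\^o's formula then gives~\eqref{eq:spde}. Since $X_0$ is independent of $\F_T$, Minkowski's inequality gives
\[
\|\mu_t([x-1,x+1])\|_2\le\int p_0(y)\,\PP\bigl(|X_t-x|\le1\mid X_0=y\bigr)^{1/2}dy
\le C\int p_0(y)e^{-c|x-y|^2}dy .
\]
The last integral is at most $Cm(x)$.
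\end{proof}

By the mimicking theorem~\cite{Gyongy,BS} and weak uniqueness~\cite{SV}, a calibrated solution has the same one-dimensional marginals as the diffusion with generator $\frac12\Sigma(\partial_{xx}-\partial_x)$. Since $\Sigma$ is H\"older continuous and uniformly elliptic, the transition density of this diffusion has upper and lower Gaussian bounds~\cite{MPZ}. Hence $X_t$ has a positive density $p(t,\cdot)$ for $t>0$, and
\begin{equation}\label{eq:p}
\partial_tp=\D(\Sigma p),\qquad p\asymp m\quad\text{if $\log p_0$ is Lipschitz}.
\end{equation}
In particular, we may assume that $K^{-2}\le L\le K^2$ everywhere.

\subsection{Potentials of one-dimensional diffusions}
Let $a(t,x)$ be Borel with values in $[\Lambda^{-1},\Lambda]$. For a square-integrable $\phi$ supported in $\{t\le0\}$, let $u^\phi$ be the solution of
\[
\partial_tu+\tfrac12a\,\partial_{xx}u+\phi=0,\qquad u=0\quad\text{for }t\ge0,
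\]
that belongs to $W^{1,2}_2$ on finite time strips. Put $Q_r=[-r^2,0]\times[-r,r]$ and $\phi_r=\one_{Q_r}/|Q_r|$. For bounded nonzero $\phi\ge0$ supported in $Q_r$ and $R\ge4r$, define
\[
M_R(\phi)=\int_\R u^\phi(-R^2,y)\,dy,\qquad
k_R^\phi(y)=\frac{u^\phi(-R^2,y)}{M_R(\phi)},\qquad
\Gamma(r,R)=M_R(\phi_r).
\]
Thus $\Gamma(r,R)$ is the average over $Q_r$ of the density which equals one at time $-R^2$.

\begin{lemma}\label{lem:pot}
The following hold with constants, including $\alpha\in(0,1)$, that depend only on $\Lambda$.
\begin{enumerate}
\item[(i)] For $u=u^\phi$, with integrals over $[-R^2,0]\times\R$,
\[
\iint e^{|x|/R}\bigl(u_t^2+u_{xx}^2+R^{-2}u_x^2\bigr)\le C\iint e^{|x|/R}\phi^2 .
\]
\item[(ii)] If $\phi,\phi'\ge0$ are supported in $Q_r$ and $R\ge4r$, then $k_R^\phi\ge c/R$ on $[-R,R]$, and
\[
|k_R^\phi(y)-k_R^{\phi'}(y)|\le C(r/R)^\alpha R^{-1}e^{-|y|/R}.
\]
\item[(iii)] If $16r\le4R\le R'$, then $\Gamma(r,R')\asymp\Gamma(r,R)\,\Gamma(R,R')$.
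\item[(iv)] For each $\eps>0$ there are $\theta_0\in(0,\frac14]$ and $\delta>0$ with the following property. If $\Gamma'$ corresponds to another such coefficient $a'$, with $|a-a'|\le\delta$, then $\Gamma'(\theta R,R)\le\theta^{-\eps}\Gamma(\theta R,R)$ for all $R>0$ and $\theta\in\{\theta_0,\theta_0^2,\dots\}$.
\end{enumerate}
\end{lemma}

Parts (ii) and (iii) are variants of the estimates of Bauman~\cite{Bauman} and Escauriaza~\cite{Esc} for adjoint solutions. Appendix~\ref{app:pot} proves the lemma.

\subsection{Stieltjes transforms}
Put $h_w(v)=v/(v-w)$ and $I=[\frac1{4K},2K]$. If $\nu$ is a nonzero positive measure on $[K^{-1},K]$ and $\operatorname{Im}w>0$, then $\nu(h_w)$ has its argument in $(0,\pi)$. Let $b(\nu)$ be the barycenter of $\nu$. The next lemma is proved in Appendix~\ref{app:st}.

\begin{lemma}\label{lem:st}
Let $\nu,\nu'$ have masses in $[\frac12,2]$, and let $w=s+i\eta$ with $0<\eta\le\frac12$. Then, with $C=C(K)$,
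\begin{gather}
\int_I|\nu(h_w)|^2ds\le\frac C\eta,\qquad
\int_I|\nu(h_w)|\,ds\le C\log\frac1\eta,\qquad
\int_I|\nu(h_w)|^{-1/2}ds\le C,\label{eq:st1}\\
|b(\nu)-b(\nu')|\le C\int_I|\arg\nu(h_w)-\arg\nu'(h_w)|\,ds+C\sqrt\eta.\label{eq:st2}
\end{gather}
\end{lemma}

\section{Block estimates and the conditional density}\label{sec:frozen}
In this section $0<\beta<\frac12$. Constants may also depend on $\beta$ and on the stated bounds for the coefficients.

\subsection{Weighted energy estimate for the frozen model}
Fix $x_0\in\R$ and $j\ge1$, and put $r=r_j$. We consider
\begin{equation}\label{eq:frozen}
d\psi_j=(\bar a\,\partial_{xx}\psi_j+F_j)\,dt+(\bar\sigma\,\partial_x\psi_j+G_j)\,dW .
\end{equation}
The coefficients $\bar a,\bar\sigma$ are bounded and independent of $x$. The functions $\psi_j,F_j,G_j$ are bounded with values in a Banach space $\mathbb B$, and have the frequency support of $\Delta_j$. We treat two cases, with constants $\lambda,h_0>0$.
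\begin{enumerate}
\item[(S)] $\mathbb B=L^2(\Omega^0)$, all terms are real and predictable, and $2\bar a-\bar\sigma^2\ge\lambda$.
\item[(D)] There is no stochastic term, and $\bar a(t)$ is an operator on a complex Banach space $\mathbb B$ with $\|\mathrm{Id}-h_0\bar a(t)\|\le1-\lambda h_0$.
\end{enumerate}
The next lemma adapts the weighted energy estimate and the localized kernel bound of~\cite[Section~4]{LTY}.

\begin{lemma}\label{lem:block}
In either case, suppose that
\begin{equation}\label{eq:N}
r^2\|F_j(t,x)\|_{\mathbb B}+r\|G_j(t,x)\|_{\mathbb B}\le N(1+|x-x_0|/r)^\beta .
\end{equation}
Then $\|\psi_j(t,x_0)\|_{\mathbb B}\le Ce^{-ct/r^2}\sup_x\|\psi_j(0,x)\|_{\mathbb B}+CN$ for every $t$.
\end{lemma}
\begin{proof}
\emph{Case (S).} For $A\ge1$, let
\[
\kappa(x)=(Ar)^{-1}\bigl(1+|x-x_0|^2/(Ar)^2\bigr)^{-1},\qquad \|f\|_\kappa^2=\int\kappa f^2 .
\]
Then $|\kappa'|\le\kappa/(Ar)$ and $\kappa(x+y)\le2(1+y^2/r^2)\kappa(x)$. Hence convolution with a Schwartz kernel at scale $r$ is bounded for $\|\cdot\|_\kappa$, uniformly in $A$. The frequency support therefore gives
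\begin{equation}\label{eq:bern}
\|\psi_j\|_\kappa\le Cr\|\partial_x\psi_j\|_\kappa,\qquad |\psi_j(x_0)|\le C_A\|\psi_j\|_\kappa,
\end{equation}
where the first constant does not depend on $A$. By It\^o's formula and integration by parts,
\begin{align*}
\frac d{dt}\E\|\psi_j\|_\kappa^2
&=\E\Bigl[-2\bar a\|\partial_x\psi_j\|_\kappa^2-2\bar a\!\int\!\kappa'\psi_j\partial_x\psi_j+2\!\int\!\kappa\psi_jF_j+\|\bar\sigma\partial_x\psi_j+G_j\|_\kappa^2\Bigr]\\
&\le\E\Bigl[-\tfrac\lambda2\|\partial_x\psi_j\|_\kappa^2+C(Ar)^{-2}\|\psi_j\|_\kappa^2+2\|\psi_j\|_\kappa\|F_j\|_\kappa+C\|G_j\|_\kappa^2\Bigr].
\end{align*}
Fix $A$ large. By \eqref{eq:N}, \eqref{eq:bern}, and $2\beta<1$, the right-hand side is at most $r^{-2}(CN^2-c\,\E\|\psi_j\|_\kappa^2)$. Gronwall's lemma and~\eqref{eq:bern} give the claim.

\emph{Case (D).} Let $\mathcal P(t,s;\xi)$ be the evolution operator of $\dot y=-\xi^2\bar a(t)y$. Writing $-h_0\bar a=(\mathrm{Id}-h_0\bar a)-\mathrm{Id}$ gives $\|\mathcal P\|\le e^{-\lambda\xi^2(t-s)}$. Duhamel's formula then gives $\|\partial_\xi^i\mathcal P\|\le C|\xi|^{-i}e^{-c\xi^2(t-s)}$ for $i\le2$.

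Multiply $\mathcal P$ by a smooth annular cutoff that equals one on the frequency support. After two integrations by parts, the inverse Fourier transform $\mathcal K_j$ of the product satisfies
\[
\|\mathcal K_j(t,s,y)\|\le Ce^{-c(t-s)/r^2}r^{-1}(1+|y|/r)^{-2}.
\]
The claim follows from $\psi_j(t)=\mathcal K_j(t,0)*\psi_j(0)+\int_0^t\mathcal K_j(t,s)*F_j(s)\,ds$.
\end{proof}

\subsection{Variable coefficients}
Consider
\begin{equation}\label{eq:lin}
d\psi=\sum_{i=0}^2\partial_x^i(a_i\psi+f_i)\,dt+\sum_{i=0}^1\partial_x^i(\sigma_i\psi+g_i)\,dW .
\end{equation}
The coefficients are bounded in $C^\beta(\R)$, uniformly in $(\omega,t)$. We assume that $(a_2,\sigma_1)$ satisfies (S) at every $x$, or that there is no stochastic term and $a_2$ satisfies (D) at every $x$.

\begin{proposition}\label{prop:sch}
Every solution of~\eqref{eq:lin} with $\|\psi\|_0<\infty$ satisfies
\[
\sup_t\|\psi(t)\|_{C^\beta}\le CD,\qquad D:=\|\psi(0)\|_{C^\beta}+\sum_i\|f_i\|_\beta+\sum_i\|g_i\|_\beta .
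\]
In case \textup{(S)}, such a solution exists whenever $D<\infty$.
\end{proposition}
\begin{proof}
Freeze $\bar a=a_2(\cdot,x_0)$ and $\bar\sigma=\sigma_1(\cdot,x_0)$. Then $\psi_j=\Delta_j\psi$ solves~\eqref{eq:frozen} with
\begin{equation}\label{eq:FG}
\begin{aligned}
F_j&=\partial_{xx}\Delta_j[(a_2-\bar a)\psi+f_2]+\textstyle\sum_{i\le1}\partial_x^i\Delta_j(a_i\psi+f_i),\\
G_j&=\partial_x\Delta_j[(\sigma_1-\bar\sigma)\psi+g_1]+\Delta_j(\sigma_0\psi+g_0).
\end{aligned}
\end{equation}
Let $S(t)$ be the supremum of $\|\psi\|_{\mathbb B}$ over $[0,t]\times\R$. The block kernels are Schwartz functions at scale $r_j$, so \eqref{eq:N} holds on $[0,t]$ with $N=Cr_j^\beta(D+S(t))$. Since $x_0$ is arbitrary, Lemma~\ref{lem:block} gives
\[
\sup_x\|\psi_j(t,x)\|_{\mathbb B}\le Cr_j^\beta(D+S(t)).
\]
Sum this over $j>J$, and estimate the blocks $j\le J$ directly from~\eqref{eq:lin}. We obtain
\[
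S(t)\le Cr_J^\beta S(t)+C_JD+C_J\Bigl(\int_0^tS(s)^2ds\Bigr)^{1/2}.
\]
For large $J$, Gronwall's lemma gives $S(T)\le CD$, and the estimate follows.

If $a_2=1$ and the other coefficients vanish, we solve each block by the heat semigroup and sum the blocks using Lemma~\ref{lem:block}. Condition (S) is preserved by convex combinations. The method of continuity therefore gives existence in general.
\end{proof}

The same statement holds from any starting time. Note that $m^{-1}\D(mf)=\frac12\partial_{xx}f+\partial_x(c_1f)+c_0f$ with $c_0,c_1\in C_b^\infty$, and that a similar identity holds for $\partial_x$. Thus Proposition~\ref{prop:sch} applies, in the norm $\|\cdot\|_{\beta,m}$, to equations written with $\D$ and $\partial_x$.

\begin{proposition}\label{prop:density}
Let $|\rho|<1$, let $\log p_0$ be Lipschitz, and let $L\in\CC^\beta$ be bounded away from zero. Let $\pi^L\in\CC^\beta_m$ be the solution of~\eqref{eq:spde} with initial value $p_0$. Then every weak solution of~\eqref{eq:sde} satisfies $\mu_t(dx)=\pi^L_t(x)\,dx$. The conditional law of its path given $\F_T$ is determined by $L$.
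\end{proposition}
\begin{proof}
The measure $\psi=\mu/m$ solves~\eqref{eq:lin} with zero forcing and $2a_2-\sigma_1^2=(1-\rho^2)VL$. Suppose that, for some $\vartheta\in[0,1]$,
\begin{equation}\label{eq:boot}
\|\psi_t([x-r,x+r])\|_2\le Cr^{1-\vartheta}\qquad\text{for all $t,x$ and $r\le1$}.
\end{equation}
By Lemma~\ref{lem:law}, this holds with $\vartheta=1$. Split the convolutions in~\eqref{eq:FG} into intervals of length $r_j$. Since $\psi\ge0$, we get~\eqref{eq:N} with $N=Cr_j^{\beta-\vartheta}$. Hence $\|\psi_j(t,x)\|_2\le Cr_j^{\beta-\vartheta}$.

Testing $\psi=\sum_j\psi_j$ against a smooth bump of width $r$ now gives
\[
r^{-1}\|\psi_t([x-r,x+r])\|_2\le C\sum_j\min\{1,(r_j/r)^2\}\,r_j^{\beta-\vartheta}\le Cr^{-(\vartheta-\beta/2)^+}.
\]
After finitely many steps, \eqref{eq:boot} holds with $\vartheta=0$. Then $\psi\in\CC^\beta$, and $\mu=\pi^L$ by Proposition~\ref{prop:sch}.

Let $t_1<\dots<t_k$, and let $f_1,\dots,f_k$ be Lipschitz with values in $[0,1]$. For $t\ge t_k$, put
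\[
\mu^k_t=\E[f_1(X_{t_1})\cdots f_k(X_{t_k})\,\delta_{X_t}\mid\F_T].
\]
This measure is dominated by $\mu_t$, solves~\eqref{eq:spde}, and starts from $f_k\mu^{k-1}_{t_k}$. By induction and Proposition~\ref{prop:sch}, it is determined by $L$. This determines all conditional finite-dimensional distributions.
\end{proof}

Finally, apply Proposition~\ref{prop:sch} to~\eqref{eq:p} with exponent $H$. The blocks of $p/m$ are $O(r_j^H)$, and their time derivatives are $O(r_j^{H-2})$. Thus, when $\log p_0$ is Lipschitz,
\begin{equation}\label{eq:pholder}
|(p/m)(z)-(p/m)(z')|\le C\,d(z,z')^H .
\end{equation}

\section{Perturbation estimate for the calibration constraint}\label{sec:pert}
We now compare two leverage functions. After conditioning at the beginning of a time window, the leading operator is that of a jump process which forgets its initial state. This yields condition (D), whatever the range of $V$.

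\begin{proposition}\label{prop:stab}
Assume the hypotheses of Theorem~\ref{thm:main}, and let $0<\beta\le H$. Let $L,L'\ge N^{-1}$ satisfy $\|L\|_\beta+\|L'\|_\beta\le N$ and $\RR(L')=0$. Let $\pi\in\CC^\beta_m$ solve~\eqref{eq:spde} for $L$, with a deterministic initial value $\tilde p_0$. Put $Z=L\,\E[V\pi]-\Sigma\,\E\pi$. Then
\[
\|L-L'\|_\beta\le C_{N,\beta}\,D,\qquad D:=\|Z\|_{\beta,m}+\|\tilde p_0-p_0\|_{\beta,m}.
\]
\end{proposition}
\begin{proof}
\emph{Step 1: The difference equation.} Write
\[
\pi'=\pi^{L'},\qquad q=\pi-\pi',\qquad \ell=L-L',\qquad J=VLq+V\ell\pi'.
\]
Let $S(t)$ be the norm $\|\ell\|_\beta$ on $[0,t]$, with $S(0)=0$. Then
\[
dq=\D J\,dt-\rho\,\partial_x\bigl(\sqrt{VL}\,q+\sqrt V(\sqrt L-\sqrt{L'})\pi'\bigr)dW .
\]
Proposition~\ref{prop:sch} gives
\begin{equation}\label{eq:q}
\|q(t)/m\|_{C^\beta}\le C(D+S(t)).
\end{equation}
Since $\RR(L')=0$, we have $\E J=\Sigma\,\E q+Z$, and so $\partial_t\E q=\D(\Sigma\,\E q+Z)$. A second application of Proposition~\ref{prop:sch} yields
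\begin{equation}\label{eq:mean}
\|\E q\|_{\beta,m}+\|\E J\|_{\beta,m}\le CD .
\end{equation}

\emph{Step 2: Conditioning and freezing.} Fix a window $[t_0,t_0+h]$. Put $\bar V=V_{t_0}$ and $\zeta=\E_{t_0}q-\E q$. In this step and the next, norms of random fields are based on $L^1(\Omega^0)$. Conditioning removes the stochastic integral, so on the window
\[
\partial_t\zeta=\D(\E_{t_0}J-\E J).
\]
Moreover,
\[
\E_{t_0}J=L\bar V\zeta+\ell\,\E_{t_0}[V\pi']+e,\qquad e:=L\bar V\,\E q+L\,\E_{t_0}[(V-\bar V)q].
\]
By~\eqref{eq:ass}, $\|V_t-\bar V\|_2\le Kh^{H/2}$. Cauchy--Schwarz, \eqref{eq:q}, and~\eqref{eq:mean} give
\begin{equation}\label{eq:e}
\|e\|_{\beta,m}\le CD+Ch^{H/2}S(t_0+h).
\end{equation}
Taking expectations in the formula for $\E_{t_0}J$, we find
\begin{equation}\label{eq:ell}
\ell=\frac{\E J-\E e-L\,\E[\bar V\zeta]}{\E[V\pi']}.
\end{equation}
By Lemma~\ref{lem:weak} and Proposition~\ref{prop:density}, $\pi'$ is the conditional density of a calibrated solution. Hence $\pi'\ge0$, and $\E[V\pi']\asymp m$ by~\eqref{eq:p}. The field $n=\E_{t_0}[V\pi']/\E[V\pi']$ thus satisfies $n\ge0$, $\E n=1$, and $\|n\|_\beta\le C$. Substituting~\eqref{eq:ell} gives
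\begin{equation}\label{eq:zeta}
\partial_t\zeta=\D(LA\zeta+f),\qquad A\zeta:=\bar V\zeta-n\,\E[\bar V\zeta],\qquad f:=e-\E J+n(\E J-\E e).
\end{equation}

\emph{Step 3: Dissipativity.} Let $\mathbb B$ be the space of complex integrable $\F_{t_0}$-measurable variables of mean zero. It contains $\zeta$ and $f$, and $A$ maps it into itself. For $y\in\mathbb B$ and $0\le\tau\le1/K$,
\[
(\mathrm{Id}-\tau A)y=(1-\tau\bar V)y+\tau n\,\E[(\bar V-K^{-1})y].
\]
Therefore $\|(\mathrm{Id}-\tau A)y\|_1\le(1-\tau/K)\|y\|_1$, and $\frac12LA$ satisfies (D).

Apply Proposition~\ref{prop:sch} to~\eqref{eq:zeta}, using~\eqref{eq:q} for the initial value. Together with \eqref{eq:mean}--\eqref{eq:ell}, this gives
\[
S(t_0+h)\le C\bigl(D+S(t_0)+h^{H/2}S(t_0+h)\bigr),
\]
where $C$ does not depend on $t_0$ or $h$. Choose $h$ with $Ch^{H/2}\le\frac12$ and iterate over finitely many windows.
\end{proof}

\section{H\"older estimate for the leverage function}\label{sec:holder}
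Let $(X,L)$ be any calibrated solution under Assumption~\ref{ass}, with any $\rho\in[-1,1]$. For $t<0$, we give $X,V,\mu,p,\Sigma$ and the filtrations their values at time zero, and we put $L=\Sigma/\E V_0$. Then \eqref{eq:cal} continues to hold.

Fix $z_0=(t_0,x_0)\in[0,T]\times\R$. Suppose that, for some $C_0\ge1$ and all $z=(t,x)$ with $t_0-C_0^{-2}\le t\le t_0$,
\begin{equation}\label{eq:hyp}
|p(z)-p(z_0)|\le C_0\,p(z_0)\,e^{C_0|x-x_0|}d(z,z_0)^H,\qquad
\bigl\|\mu_t(e^{-2C_0|\cdot-x_0|})\bigr\|_2\le C_0\,p(z_0).
\end{equation}
In this section, the objects of Lemma~\ref{lem:pot} are translated so that their origin is $z_0$. Constants depend only on $K,H,C_0$.

\begin{proposition}\label{prop:holder}
There is $\beta=\beta(K,H)\in(0,H)$ such that \eqref{eq:hyp} implies
\[
\inf_{l\in\R}\frac1{|Q_r|}\iint_{Q_r}|L-l|\le Cr^\beta,\qquad 0<r\le1 .
\]
\end{proposition}

\subsection{Freezing the variance on a parabolic window}
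For $R\le1/(8C_0)$, put $t_R=t_0-R^2$ and define the weighted energy
\[
\mathcal E_R(f)^2=R^{-3}\int_{t_R}^{t_0}\!\int_\R e^{-|x-x_0|/R}|f(t,x)|^2\,dx\,dt .
\]
For $w=s+i\eta$ with $s\in I$ and $0<\eta\le\frac12$, let
\[
U_w(t,x)=\E[h_w(V_t)\mid X_t=x]\,\frac{p(t,x)}{p(z_0)},\qquad U_w(\phi)=\iint\phi\,U_w .
\]
We use Lemma~\ref{lem:pot} with $a=sL$ and $\Lambda=4K^3$, and write $M^s_R$ and $\Gamma_s$ to show the dependence on $s$. Put
\[
c_w(\phi)=\int k_R^\phi(y)\,U_w(t_R,y)\,dy.
\]
The next lemma is the approximate form of~\eqref{eq:scalar}.

\begin{lemma}\label{lem:dual}
If $\phi\ge0$ is bounded, nonzero, and supported in $Q_{R/4}$, then
\[
|U_w(\phi)-M_R^s(\phi)\,c_w(\phi)|\le CR^{3/2}\|\phi\|_{L^2}\bigl(\eta^{-2}R^{H/4}+\eta\,\mathcal E_R(U_w)\bigr).
\]
\end{lemma}
\begin{proof}
\emph{Step 1: Energy of the freezing error.} Let
\[
g(t,x)=\E\bigl[|V_t-V_{t_R}|\bigm|X_t=x\bigr]\frac{p(t,x)}{p(z_0)},\qquad
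\chi=\E_{t_R}|V_t-V_{t_R}|,\qquad \varphi(x)=e^{-|x-x_0|/(2R)}.
\]
We have $\varphi(X_t)\le\varphi(X_{t_R})e^{|X_t-X_{t_R}|/(2R)}$. On the window, the last factor has bounded second moment given $\G_{t_R}$. Conditional Cauchy--Schwarz and compatibility give
\begin{align*}
\E\bigl[|V_t-V_{t_R}|\varphi(X_t)\bigr]&\le C\,\E[\chi^{1/2}\varphi(X_{t_R})]\\
&\le CR^{H/2}\,\E\varphi(X_{t_R})+C\,\PP(\chi>R^H)^{1/2}\|\mu_{t_R}(\varphi)\|_2 .
\end{align*}
By~\eqref{eq:ass}, $\PP(\chi>R^H)\le CR^4$. By~\eqref{eq:hyp}, the right-hand side is then at most $CR^{1+H/2}p(z_0)$. Since also $g\le Ce^{2C_0|x-x_0|}$, we obtain $\mathcal E_R(g)\le CR^{H/4}$.

\emph{Step 2: Duality.} Let $u=u^\phi$. The variable $h_w(V_{t_R})$ is known at the beginning of the window. It\^o's formula, extended to $W^{1,2}_2$ by approximation, therefore gives
\begin{multline}\label{eq:ito}
\E[h_w(V_{t_R})u(t_R,X_{t_R})]\\
=\E\int_{t_R}^{t_0}h_w(V_{t_R})\Bigl\{\phi+\tfrac12L(s-V_t\one_{t>0})u_{xx}+\tfrac12LV_t\one_{t>0}u_x\Bigr\}(t,X_t)\,dt .
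\end{multline}
Divide by $p(z_0)$. The left-hand side becomes $M_R^s(\phi)c_w(\phi)$. Put $\Phi=R^{3/2}\|\phi\|_{L^2}$. By Lemma~\ref{lem:pot}(i), every function $f$ on the window satisfies
\[
\iint|f|\bigl(\phi+|u_{xx}|+R^{-1}|u_x|\bigr)\le C\Phi\,\mathcal E_R(f).
\]
As $|h_w|\le C/\eta$, the term with $u_x$ is at most $C\Phi R/\eta$. As $|h_w'|\le C\eta^{-2}$, replacing $h_w(V_{t_R})$ by $h_w(V_t)$ in the other two terms costs at most $C\Phi\eta^{-2}\mathcal E_R(g)$. The term with $\phi$ then equals $U_w(\phi)$.

For the term with $u_{xx}$, we use $(v-s)h_w(v)=v+i\eta h_w(v)$ and~\eqref{eq:cal}. For $t>0$, they show that $u_{xx}$ is integrated against
\[
-\tfrac12\bigl(\Sigma p/p(z_0)+i\eta LU_w\bigr).
\]
For $t<0$, it is integrated against $\Sigma p/p(z_0)$ times a constant of size at most $C/\eta$, because $X_0$ and $V_0$ are independent. Since $\int u_{xx}\,dx=0$, we may subtract $\Sigma(z_0)$ from $\Sigma p/p(z_0)$. By \eqref{eq:ass} and~\eqref{eq:hyp}, the difference has energy $\mathcal E_R$ at most $CR^H$. Adding the errors proves the lemma.
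\end{proof}

\subsection{Comparison of arguments}
Set $\eps=\alpha/10$ and $N=100/H$, with $\alpha$ from Lemma~\ref{lem:pot}.

\begin{lemma}\label{lem:phase}
Let $\theta>0$ be sufficiently small, let $R\le\theta^N$, and let $\eta=\theta^{10}$. Let $\phi,\phi'$ be probability densities supported in $Q_{\theta R}$ and bounded by $(\theta^2R)^{-3}$. Then there is a subset of $I$ of measure at most $C\theta^{\eps/2}$ outside which the following holds. If $M_R^s(\phi)\le2\theta^{-5\eps}$, then
\[
|\arg U_w(\phi)-\arg U_w(\phi')|\le C\theta^{3\eps},\qquad
M_R^s(\phi')\le2\theta^{-2\eps}M_R^s(\phi).
\]
\end{lemma}
\begin{proof}
We have $R^{3/2}\|\phi\|_{L^2}\le\theta^{-3}$ and $\eta^{-2}R^{H/4}\le\theta^5$. By~\eqref{eq:st1}, $\int_I\eta^2\mathcal E_R(U_w)^2ds\le C\theta^{10}$. Thus the error in Lemma~\ref{lem:dual} has norm at most $C\theta^2$ in $L^2(I)$. Lemma~\ref{lem:pot}(ii) and~\eqref{eq:st1} give
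\[
\int_I|c_w(\phi)-c_w(\phi')|\,ds\le C\theta^{10\eps}\log(1/\theta).
\]
Also $U_w(\phi)=\nu_\phi(h_w)$ for a positive measure $\nu_\phi$ on $[K^{-1},K]$ of mass $\iint\phi\,p/p(z_0)\in[\frac12,2]$, so \eqref{eq:st1} applies to it. By Chebyshev's inequality, outside a set of measure $C\theta^{\eps/2}$ we have
\[
\theta^\eps\le|U_w(\phi)|\le\theta^{-\eps},\qquad
|U_w(\phi)-M_R^s(\phi)c_w(\phi)|\le\theta,\qquad
|c_w(\phi)-c_w(\phi')|\le\theta^{9\eps},
\]
and the first two bounds also hold for $\phi'$.

If $M_R^s(\phi)\le2\theta^{-5\eps}$, then $|c_w(\phi)|\ge\theta^{6\eps}/4$. Hence $|c_w(\phi')/c_w(\phi)-1|\le4\theta^{3\eps}$, and so
\[
\Bigl|\frac{U_w(\phi')}{U_w(\phi)}\,\frac{M_R^s(\phi)}{M_R^s(\phi')}-1\Bigr|\le C\theta^{3\eps}.
\]
This implies both conclusions.
\end{proof}

The hypothesis on $M^s_R$ is easy to verify when $s$ lies below the range of $V$. We propagate it to all of $I$ in small steps.

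\begin{lemma}\label{lem:growth}
There are $\theta_1\in(0,\frac14]$ and $R_1>0$ such that $\Gamma_s(\theta R,R)\le\theta^{-5\eps}$ for all $s\in I$, $R\le R_1$, and $\theta\in\{\theta_1,\theta_1^2,\dots\}$.
\end{lemma}
\begin{proof}
Take $\theta_0,\delta$ from Lemma~\ref{lem:pot}(iv). Divide $I$, from left to right, into intervals $I_0,\dots,I_n$ of equal length at most $\min\{\delta/(2K^2),1/(4K)\}$. Let $\theta_1$ be a sufficiently high power of $\theta_0$. In particular, we require the exceptional set of Lemma~\ref{lem:phase} for $\theta=\theta_1$ to have measure less than $|I_0|$. We prove by induction on $i$ that
\begin{equation}\label{eq:ind}
\Gamma_s(\theta_1R,R)\le\theta_1^{-4\eps}\qquad\text{for all $s\in I_i$ and $R\le\theta_1^{N+i}$}.
\end{equation}

For $s\in I_0$ we have $s\le1/(2K)$, so $|h_w|\le2$ and $\operatorname{Re}h_w\ge c$ on $[K^{-1},K]$. Take $\phi=\phi_{\theta_1R}$ and $\eta=\theta_1^{10}$. Lemma~\ref{lem:pot}(ii) gives $\operatorname{Re}c_w(\phi)\ge c$. Lemma~\ref{lem:dual} then gives $\Gamma_s(\theta_1R,R)\le C$. This proves~\eqref{eq:ind} for $i=0$.

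Assume~\eqref{eq:ind} for some $i<n$, and let $R\le\theta_1^{N+i}$. Apply Lemma~\ref{lem:phase} to $\phi=\phi_{\theta_1R}$ and $\phi'=\phi_{\theta_1^2R}$, and choose a nonexceptional $s\in I_i$. By Lemma~\ref{lem:pot}(iii),
\[
\Gamma_s(\theta_1^2R,\theta_1R)\le C\,\frac{\Gamma_s(\theta_1^2R,R)}{\Gamma_s(\theta_1R,R)}\le C\theta_1^{-2\eps}.
\]
By Lemma~\ref{lem:pot}(iv), every $s'\in I_{i+1}$ satisfies $\Gamma_{s'}(\theta_1^2R,\theta_1R)\le C\theta_1^{-3\eps}\le\theta_1^{-4\eps}$. This is~\eqref{eq:ind} for $i+1$.

Finally, put $R_1=\theta_1^{N+n}$. Lemma~\ref{lem:pot}(iii) gives $\Gamma_s(\theta_1^kR,R)\le(C\theta_1^{-4\eps})^k\le\theta_1^{-5\eps k}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:holder}]
Let $\theta$ be a high power of $\theta_1$, and put $R=\theta^N$, $r=\theta R$, and $\eta=\theta^{10}$. Let $l$ be a median on $Q_r$ of the function $\Sigma/L=\E[V_t\mid X_t=x]$. Split $Q_r$ into two sets of equal measure, on which $\Sigma/L\ge l$ and $\Sigma/L\le l$ respectively. Let $\phi,\phi'$ be their normalized indicators.

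Since $\phi\le2\phi_r$, Lemma~\ref{lem:growth} gives $M_R^s(\phi)\le2\theta^{-5\eps}$ for all $s\in I$. Lemma~\ref{lem:phase} and~\eqref{eq:st2} then yield
\[
|b(\nu_\phi)-b(\nu_{\phi'})|\le C\theta^{\eps/2}.
\]
By~\eqref{eq:hyp}, $b(\nu_\phi)=\iint\phi\,\Sigma/L+O(r^H)$, and likewise for $\phi'$. Hence
\[
\frac1{|Q_r|}\iint_{Q_r}|\Sigma/L-l|=\frac12\iint(\phi-\phi')\,\Sigma/L\le Cr^\beta,\qquad \beta:=\frac{\eps}{2N+2}.
\]
These radii $r$ form a geometric sequence, so the bound on the mean oscillation extends to all $r\le1$. The claim for $L$ follows because $\Sigma$ is H\"older continuous and both functions are bounded above and away from zero.
\end{proof}

\section{Global solvability and uniqueness}\label{sec:proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: Regularity.} Let $(X,L)$ be a calibrated solution. By \eqref{eq:p}, \eqref{eq:pholder}, and Lemma~\ref{lem:law}, condition~\eqref{eq:hyp} holds at every $z_0\in[0,T]\times\R$ with the same $C_0$. Proposition~\ref{prop:holder} and Campanato's characterization of H\"older spaces give~\eqref{eq:main}.

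\emph{Step 2: Uniqueness.} Let $L,L'$ belong to two calibrated solutions. Both lie in $\CC^\beta$ by Step~1, so $\RR(L)=\RR(L')=0$ by Proposition~\ref{prop:density}. Proposition~\ref{prop:stab} gives $L=L'$. Proposition~\ref{prop:density} then identifies the conditional laws.

\emph{Step 3: Existence.} For $\tau\in[0,1]$, the process $V^\tau=1-\tau+\tau V$ satisfies Assumption~\ref{ass} with the same constants. Let $\RR_\tau$ be the corresponding map~\eqref{eq:R}, from an open subset of $\CC^\beta$ into $\CC^\beta_m$.

The coefficients of~\eqref{eq:spde} depend smoothly on $(\tau,L)$. By Proposition~\ref{prop:sch} and a Neumann series, so does $\RR_\tau(L)$. Its derivatives of order at most two are bounded on sets where $\|L\|_\beta$ and $\sup(1/L)$ are bounded.

Suppose that $\RR_\tau(L_\tau)=0$. By Lemma~\ref{lem:weak} and Proposition~\ref{prop:density}, $L_\tau$ belongs to a calibrated solution for $V^\tau$. Step~1 gives $L_\tau\ge K^{-2}$ and $\|L_\tau\|_\beta\le C$. Apply Proposition~\ref{prop:stab} to $L'=L_\tau$ and $L=L_\tau+\delta\ell$, and let $\delta\to0$. We obtain
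\[
\|\ell\|_\beta\le C\|D\RR_\tau(L_\tau)\ell\|_{\beta,m},\qquad \ell\in\CC^\beta .
\]
All these constants are independent of $\tau$. If $D\RR_\tau(L_\tau)$ is invertible, the implicit function theorem therefore applies on an interval of fixed length around $\tau$. On that interval it produces zeros at which the derivative is again invertible.

At $\tau=0$ we have $\RR_0(L)=(L-\Sigma)\,\E\pi^L$. Thus $L_0=\Sigma$ is a zero, and the derivative $\ell\mapsto p\ell$ is invertible by \eqref{eq:p} and~\eqref{eq:pholder}. We reach $\tau=1$ in finitely many steps.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:strong}]
For $|h|\le1$, let a superscript $h$ denote translation by $h$ in $x$. The function $L^h$ is calibrated to the data $(\Sigma^h,p_0^h)$. Apply Proposition~\ref{prop:stab} to the pair $(L^h,L)$, with $\tilde p_0=p_0^h$ and $Z=(\Sigma^h-\Sigma)p^h$. The additional assumptions give $D\le C|h|$, so $L$ is Lipschitz in $x$. Every calibrated solution thus solves the same equation~\eqref{eq:sde} with Lipschitz coefficients.
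\end{proof}

\section{Application to a deterministic spot price}\label{sec:app}
Proposition~\ref{prop:holder} is local and does not involve $\rho$. It therefore gives existence for the initial condition used in practice.

\begin{theorem}\label{thm:dirac}
Under Assumption~\ref{ass}, a calibrated solution exists for every initial law and every $\rho\in[-1,1]$. Its leverage function is locally H\"older continuous on $(0,T]\times\R$.
\end{theorem}
\begin{proof}
Convolve the initial law with the density $\frac k2e^{-k|x|}$. The result is a density with a Lipschitz logarithm. Choose $\rho_k\to\rho$ with $|\rho_k|<1$. Let $(X^k,L_k)$ be the solution from Theorem~\ref{thm:main}, with marginal densities $p_k$.

Fix $t_1>0$. By the Gaussian bounds, the $p_k$ are uniformly bounded on $[t_1/2,T]\times\R$, and uniformly bounded below on its compact subsets. Apply Lemma~\ref{lem:block} and~\eqref{eq:FG} to the equation in~\eqref{eq:p}, starting at time $t_1/2$. On $[t_1,T]$ this gives
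\[
|\Delta_jp_k|\le C_{t_1}\bigl(e^{-ct_1/r_j^2}+r_j^H\bigr).
\]
As in~\eqref{eq:pholder}, the $p_k$ are thus uniformly H\"older continuous on $[t_1,T]\times\R$.

Consequently \eqref{eq:hyp} holds uniformly in $k$ for $z_0$ in a compact subset of $(0,T]\times\R$. For the second inequality in~\eqref{eq:hyp}, it suffices to bound the left-hand side by one. By Proposition~\ref{prop:holder}, a subsequence of $L_k$ converges locally uniformly on $(0,T]\times\R$ to a locally H\"older continuous function $L$.

By Lemma~\ref{lem:weak}, a further subsequence of $X^k$ converges stably to a weak solution $X$ for $(L,\rho)$. For bounded continuous $f$,
\[
\E\int_0^T\bigl(V_tL_k(t,X^k_t)-\Sigma(t,X^k_t)\bigr)f(t,X^k_t)\,dt=0 .
\]
This identity passes to the stable limit and gives~\eqref{eq:cal}.
\end{proof}

\appendix
\section{Estimates for potentials}\label{app:pot}
\begin{proof}[Proof of Lemma~\ref{lem:pot}]
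\emph{Step 1: Energy estimate and representation.} The derivative $q=u_x$ solves
\[
\partial_tq+\partial_x(\tfrac12a\,\partial_xq+\phi)=0.
\]
Multiply by $qe^{|x|/R}$, first with a truncated weight, and apply Gronwall's lemma on $[-R^2,0]$. This proves (i). The unweighted estimate and the method of continuity give existence and uniqueness of $u^\phi$.

Let $Y$ be the diffusion with generator $\frac12a\,\partial_{xx}$. For bounded $\phi$, the It\^o--Krylov formula~\cite{Krylov} gives $u^\phi(t,y)=\E_{t,y}\int_t^0\phi(t',Y_{t'})\,dt'$. The process $Y$ is a Brownian motion run with a clock of speed in $[\Lambda^{-1},\Lambda]$. It therefore has Gaussian tails. Also, with probability bounded below, it reaches a given point within a given time and then stays near it for a given time. We call this the \emph{tube property}; its constants are invariant under parabolic scaling.

\emph{Step 2: Harnack bounds.} Let $\mathcal S_r$ be the set of potentials of bounded signed functions supported in $Q_r$ that are nonnegative outside $Q_r$. Put
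\[
P_\ell=[-4\ell^2,-2\ell^2]\times[-2\ell,2\ell],\qquad S_\ell(u)=\sup_{\partial Q_\ell}u,\qquad z_R=(-R^2,0).
\]
Let $g_\ell$ be the potential of $\ell^{-2}\one_{P_\ell}$. Then $g_\ell\in\mathcal S_{2\ell}$ and $g_\ell\le2\,\PP(\text{hit }P_\ell)$.

Let $u\in\mathcal S_{\ell/2}$. Optional stopping gives
\begin{equation}\label{eq:up}
u\le S_\ell(u)\,\PP(\text{hit }Q_\ell)\qquad\text{outside }Q_\ell .
\end{equation}
The Krylov--Safonov Harnack inequality~\cite{KS} bounds a nonnegative solution at a point by a constant times its value at an earlier point. The constant depends only on $\Lambda$ and the relative position of the points in the domain. Apply it along chains running backward in time around $Q_{\ell/2}$. With~\eqref{eq:up}, this gives $u\asymp S_\ell(u)$ on $P_\ell$. In particular, $S_{2\ell}(u)\asymp S_\ell(u)$. Stopping on reaching $P_\ell$ or time $-2\ell^2$ gives
\begin{equation}\label{eq:low}
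u\ge c\,S_\ell(u)\,g_\ell\qquad\text{outside }Q_{\ell/2}.
\end{equation}
Taking $\ell=R/2$, we also obtain for $u\in\mathcal S_{R/4}$
\begin{equation}\label{eq:profile}
c\,u(z_R)\one_{|y|\le R}\le u(-R^2,y)\le Cu(z_R)e^{-|y|/R},\qquad u(z_R)\asymp S_{R/2}(u).
\end{equation}
Thus $M_R(\phi)\asymp R\,u^\phi(z_R)$, and the first assertion of (ii) follows.

\emph{Step 3: Doubling.} We use a maximal-scale argument in the spirit of~\cite{FS}. Start $Y$ from $z_R$, and let $h(\ell)$ be the probability of hitting $Q_\ell$. Put $g(\ell)=g_\ell(z_R)$ for $\ell\le R/2$, and $g(\ell)=1$ otherwise. The tube property gives $g>0$ and $g(2\ell)\le Cg(\ell)$. For $\ell\le R/2$ and $k\ge1$, it also gives $\PP(|Y_{-4\ell^2}|\le2^k\ell)\le C_kg(\ell)$. Decomposing according to the size of $Y_{-4\ell^2}$, we find
\[
h(\ell)\le C_k\,g(\ell)+C\sum_{j>k}e^{-c4^j}h(2^j\ell).
\]
The finite number $A=\sup_{j\ge0}h(2^j\ell)/g(2^j\ell)$ therefore satisfies $A\le C_k+CA\sum_{j>k}C^je^{-c4^j}$. Choosing $k$ large gives $h\le Cg$. Together with \eqref{eq:up} and~\eqref{eq:low}, this shows that
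\begin{equation}\label{eq:factor}
u(z_R)\asymp S_\ell(u)\,g_\ell(z_R)\qquad\text{for $u\in\mathcal S_{\ell/2}$ and $\ell\le R/2$}.
\end{equation}

\emph{Step 4: Proof of (ii).} Let $u,u'$ be the multiples of $u^\phi,u^{\phi'}$ that equal one at $z_R$. By \eqref{eq:low} and~\eqref{eq:factor}, both dominate $c\,g_{2r}/g_{2r}(z_R)$ outside $Q_r$, for some $c\in(0,\frac12]$. Subtract this function from both. The remainders belong to $\mathcal S_{4r}$ and equal $1-c$ at $z_R$.

Perform this subtraction $J$ times in all, where $J$ is the largest integer with $4^Jr\le R/4$. Applying~\eqref{eq:profile} to the last two remainders gives
\[
|u-u'|(-R^2,y)\le C(1-c)^Je^{-|y|/R}.
\]
The integrals of $u(-R^2,\cdot)$ and $u'(-R^2,\cdot)$ are comparable to $R$ and differ by at most $C(1-c)^JR$. Dividing by them proves (ii).

\emph{Step 5: Proof of (iii) and (iv).} Apply~\eqref{eq:factor} at $z_{R'}$, with $\ell=2R$, to $u^{\phi_r}$ and $u^{\phi_R}$. This gives
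\[
\frac{\Gamma(r,R')}{\Gamma(R,R')}\asymp\frac{S_{2R}(u^{\phi_r})}{S_{2R}(u^{\phi_R})}.
\]
The numerator on the right is comparable to $\Gamma(r,R)/R$ by Step~2. The denominator is comparable to $1/R$ by the tube property. This proves (iii).

For (iv), the difference of the potentials for $a$ and $a'$ is the potential, for $a'$, of $\frac12(a-a')u_{xx}$. Two applications of (i) give
\[
|\Gamma(\theta_0R,R)-\Gamma'(\theta_0R,R)|\le C\delta\,\theta_0^{-3/2}.
\]
The tube property gives $\Gamma(\theta_0R,R)\ge c(\theta_0)>0$. For small $\delta$ we thus have $\Gamma'(\theta_0R,R)\le2\Gamma(\theta_0R,R)$ for all $R$. By (iii), $\Gamma'(\theta_0^kR,R)\le C_1^k\,\Gamma(\theta_0^kR,R)$, where $C_1$ depends only on $\Lambda$. It suffices to choose $\theta_0$ with $\theta_0^{-\eps}\ge C_1$, and then $\delta$.
\end{proof}

\section{Estimates for Stieltjes transforms}\label{app:st}
\begin{proof}[Proof of Lemma~\ref{lem:st}]
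The first two bounds in~\eqref{eq:st1} follow from Minkowski's inequality and $|h_w(v)|\le K/|v-w|$. For the third, put $f(w)=\nu(h_w)$. The function $\operatorname{Re}\,(-if)^{-1/2}$ is harmonic in the upper half-plane and is at least $2^{-1/2}|f|^{-1/2}$. Its Poisson integral over the line $\operatorname{Im}w=\eta$, evaluated at $i(1+\eta)$, is at most its value at that point. This value is bounded by $C$, which proves the third bound.

For~\eqref{eq:st2}, multiply each measure by a positive constant so that its first moment is one. This changes neither barycenters nor arguments. Put
\[
F(w)=\log\nu(h_w)-\log\nu'(h_w).
\]
Then $F(w)=O(1/|w|)$ at infinity, and $F(2i\eta)=\log b(\nu')-\log b(\nu)+O(\eta)$. Cauchy's formula in the half-plane $\operatorname{Im}w>\eta$ gives
\[
F(2i\eta)=\frac1\pi\int_\R\frac{\operatorname{Im}F(s+i\eta)}{s-i\eta}\,ds .
\]
For $s\notin I$, the arguments of all the numbers $h_w(v)$, $v\in[K^{-1},K]$, lie in one interval of length $C\eta/(1+|s|)$. Hence $|\operatorname{Im}F(s+i\eta)|\le C\eta/(1+|s|)$ there, and this part of the integral is $O(\eta\log(1/\eta))$. On $I$ the denominator is bounded away from zero. This proves~\eqref{eq:st2}.
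\end{proof}

\end{document}
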